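# Existence of a front invading an unstable equilibrium at the linear speed and frequency for dissipative parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dissipative parabolic systems
$$u_t=P(\partial_x)u+f(u)$$
on the real line are considered, of any order and with any number of components. The linearization at an unstable equilibrium singles out a speed, a frequency and a decay rate. It is proved that the nonlinear system has a front with this speed and this frequency, decaying at least at this rate, unless it has a faster pushed front whose profile does not depend on time. For odd nonlinearities there is no exception. No gradient structure, comparison principle or small parameter is needed, so that the result covers pattern-forming fronts far from onset, including subcritical ones. For gradient systems, a question of Oliver-Bonafoux and Risler is also answered, negatively: the linear and nonlinear invasion speeds may coincide although no pulled front exists.

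## 1 Introduction

### 1.1 System

This paper deals with semilinear systems
$$u_t=P(\partial_x)u+f(u),\qquad P(\nu)=\sum_{j=1}^{2m}\nu^jP_j,\tag{1}$$
for an unknown $u(x,t)\in\mathbb R^d$ defined for all real $x$. The $P_j$ are real $d\times d$ matrices and $f$ is of class $C^1$. Parabolicity is understood in Petrovskii's sense:
$$\text{every eigenvalue of }(-1)^mP_{2m}\text{ has negative real part.}\tag{H$_{\rm par}$}$$
The system then generates a local semi-flow $(S_t)$ on bounded continuous functions.

Fix a closed convex set $\mathcal C\subset\mathbb R^d$ of admissible values, with nonempty interior and containing $0$. Typical choices are $\mathbb R^d$ and the positive orthant. Let $\mathcal B_r$ be the set of continuous functions $u:\mathbb R\to\mathcal C$ with $\|u\|_\infty\le r$. The semi-flow is assumed to be dissipative: there is $R>0$ such that, for every $r>0$ and suitable $b(r)\ge r$ and $t(r)\geq 0$,
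$$S_t\mathcal B_r\subset\mathcal B_{b(r)}\ \text{ for all }t\ge0,\qquad S_t\mathcal B_r\subset\mathcal B_R\ \text{ for all }t\ge t(r).\tag{H$_{\rm diss}$}$$
If $\mathcal C$ is bounded, this only says that $\mathcal C$ is an invariant region. Other sufficient conditions are given in Lemma 4.1.

Finally, set $A(\nu)=P(\nu)+Df(0)$. The origin is assumed to be an unstable equilibrium:
$$f(0)=0,\quad\text{and }A(ik)\text{ has an eigenvalue with positive real part for some }k\in\mathbb R.\tag{H$_{\rm unst}$}$$

### 1.2 Rigid/modulated fronts

Write $\tau_yu=u(\cdot+y)$, and let $\Phi_{c,t}=\tau_{ct}S_t$ be the semi-flow in the frame of speed $c$. For $T>0$ put $\mathbb T_T=\{T\}$, and put $\mathbb T_0=(0,+\infty)$.

**Definition 1.1** (front). Let $c\in\mathbb R$ and $T\ge0$. A *front of speed $c$ and period $T$* is a bounded continuous function $\phi:\mathbb R\to\mathcal C$, not identically zero, which tends to $0$ at $+\infty$ and satisfies
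$$\Phi_{c,t}\phi=\phi\quad\text{for all }t\in\mathbb T_T .$$
A front of period $0$ is called *rigid*.

A rigid front is the profile of a solution $\phi(x-ct)$. A front of period $T>0$ gives a modulated wave, that is, an entire solution with $u(x+cT,t+T)=u(x,t)$. Periods are not required to be minimal.

### 1.3 Linearization at the invaded equilibrium

In the frame of speed $c$, the linear modes $e^{\lambda t+\nu x}$ correspond to the zeros of
$$\Delta_c(\lambda,\nu)=\det\bigl(A(\nu)+(c\nu-\lambda)I\bigr).$$
Let $\alpha(\nu)$ be the largest real part of an eigenvalue of $A(\nu)$. By (H$_{\rm par}$),
$$\alpha(\nu)\to-\infty\quad\text{as }|\operatorname{Im}\nu|\to\infty,\text{ uniformly on vertical strips.}\tag{2}$$
Hence $s(\eta)=\max_{k\in\mathbb R}\alpha(-\eta+ik)$ is a continuous function of $\eta$.

The ratio $s(\eta)/\eta$ tends to $+\infty$ as $\eta\to0^+$, because $s(0)>0$. It also tends to $+\infty$ as $\eta\to+\infty$, because $\alpha(\nu)$ grows like $|\nu|^{2m}$ along the ray of direction $ie^{i\pi/2m}$.

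**Definition 1.2** (linear speed, decay rate and frequency). The *linear speed* is
$$c_*=\min_{\eta>0}s(\eta)/\eta,$$
and the *linear decay rate* $\eta_*$ is the smallest minimizer. A real number $\omega_*$ is a *linear frequency* if there are zeros $(\lambda_n,\nu_n)$ of $\Delta_{c_*}$ such that
$$\operatorname{Re}\lambda_n>0,\qquad \operatorname{Re}\nu_n>-\eta_*,\qquad(\lambda_n,\nu_n)\to(i\omega_*,\nu_*)\ \text{ with }\operatorname{Re}\nu_*=-\eta_*.\tag{3}$$
The associated *linear period* is $T_*=2\pi/|\omega_*|$ if $\omega_*\ne0$, and $T_*=0$ if $\omega_*=0$.

A linear frequency always exists. Indeed, let $\eta_n$ increase strictly to $\eta_*$, and choose zeros with $\operatorname{Re}\nu_n=-\eta_n$ and $\operatorname{Re}\lambda_n=s(\eta_n)-c_*\eta_n>0$. They are bounded by (2), and a convergent subsequence satisfies (3). One linear frequency is fixed from now on.

*Remark.* The usual setting of pulled invasion is the following; for $\omega=0$ it covers Hypothesis 1 of [2, 4]. For some speed $c$ and some $\eta>0$ one has $s(\eta)=c\eta$, and $\Delta_c$ has a pinched double root $(i\omega,\nu)$ with $\operatorname{Re}\nu=-\eta$. As $\lambda$ moves from $i\omega$ to $i\omega+\infty$, the two roots issuing from $\nu$ sweep all other vertical lines, so that $s(\eta')>c\eta'$ for $\eta'\ne\eta$. Therefore $(c,\eta)=(c_*,\eta_*)$, and $\omega$ is a linear frequency.

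If $d=1$ and $P$ is even of degree four, the maximum defining $s$ is attained at a single pair $\pm k$. Then $s$ is differentiable, and $s'(\eta_*)=c_*$ gives the saddle point equation $A'(\nu_*)+c_*=0$ of Dee and Langer [8].

When several unrelated modes are marginal in the optimal weight, $c_*$ may exceed the pointwise spreading speed studied in [16]. All the results below concern $c_*$.

### 1.4 Pushed/pulled fronts

For $\theta\ge0$, set $\|u\|_\theta=\sup_x e^{\theta x}|u(x)|$. The *steepness* of a front $\phi$ is
$$\sup\{\theta\ge0:\|\phi\|_\theta<\infty\}\in[0,+\infty].$$

**Definition 1.3** (pulled, pushed and critical fronts). A front is

- *pulled* if its speed is $c_*$ and its steepness is $\eta_*$;
- *pushed* if its speed is at least $c_*$ and its steepness is greater than $\eta_*$;
- *critical* if its speed is $c_*$, its period is $T_*$, and its steepness is at least $\eta_*$.

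Thus a critical front is pulled, except in the borderline case of a pushed front with exactly the linear speed and period. For rigid fronts of $u_t=u_{xx}-\nabla V(u)$ with speed at least $c_*$, the first two notions agree with those of [19].

### 1.5 Main results

**Theorem 1.** *Assume* (H$_{\rm par}$), (H$_{\rm diss}$) *and* (H$_{\rm unst}$). *Then at least one of the following holds.*

1. *There exists a critical front.*
2. *There exists a **rigid** pushed front with speed greater than $c_*$.*

*If $f$ is odd and $\mathcal C=-\mathcal C$, then conclusion 1 always holds.*

In particular, the equilibrium is always invaded by a pulled or a pushed front. When $\omega_*\neq0$, the word "rigid" makes the statement much stronger than this dichotomy: the faster modulated pushed fronts expected in subcritical pattern formation are no obstruction to the existence of a critical front.

The second alternative cannot be dropped. For $u_t=u_{xx}+u(1-u)(1+\beta u)$ with $\beta>2$ and $\mathcal C=[0,1]$, there is no rigid front of speed $c_*$ [15].

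**Corollary 1** (gradient systems). *Let $f=-\nabla V$ with $V(0)=0$ and $\nabla V(0)=0$, and let $P$ be even with symmetric coefficients.*

1. *Suppose that $P(\nu)=\nu^2D$ with $D$ positive definite, that $D^2V(0)$ has a negative eigenvalue, and that*
$$\liminf_{|u|\to\infty}\ u\cdot\nabla V(u)/|u|^2>0.\tag{H$_{\rm coerc}$}$$
*Then there is a rigid front which is pulled or pushed. At $-\infty$ it accumulates only at critical points where $V<0$.*
2. *Suppose that the hypotheses of Theorem 1 hold and that $V\ge0$. Then $c_*>0$, $T_*>0$, and there is a critical front $\phi$. Every locally uniform limit point of $\tau_y\phi$ as $y\to-\infty$ is a nonconstant stationary solution with spatial period $c_*T_*$.*

The length $c_*T_*$ is the wavelength predicted in [8]. Conclusion 2 applies to the Swift–Hohenberg equation
$$u_t=-(1+\partial_x^2)^2u+\mu u+\beta u^2-u^3,\qquad0<\mu<1,\quad\beta^2\le\tfrac92(1-\mu),$$
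and this range contains strongly subcritical cases. With the nonlinearity $\mu u+\beta u^3-u^5$, the odd case of Theorem 1 gives a critical front for all $\mu>0$ and all real $\beta$.

**Corollary 2** (pulled fronts). *Assume the hypotheses of Theorem 1.*

1. *If the matrices $A(\nu)$ are normal (for instance if $d=1$) and $u\cdot(f(u)-Df(0)u)<0$ for $u\ne0$, then there is a pulled front of period $T_*$.*
2. *If $\mathcal C=\mathbb R^2\simeq\mathbb C$ and (1) reads $u_t=(1+i\beta)u_{xx}+u+h(|u|^2)u$, with $h$ complex valued and $h(0)=0$, then there is a pulled front of the form $e^{i\beta t}\phi(x-c_*t)$, where $c_*=2\sqrt{1+\beta^2}$.*

Conclusion 1 applies to $u_t=-\gamma u_{xxxx}+u_{xx}+u-u^3$ for every $\gamma>0$. This includes the range $\gamma>1/12$, in which time-periodic fronts were predicted in [9]. Conclusion 2 covers the dissipative cubic complex Ginzburg–Landau equation for all values of its dispersion coefficients.

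The last result concerns $u_t=u_{xx}-\nabla V(u)$. Let $H^1_c$ be the space of functions $w$ such that $e^{c\xi/2}w$ and $e^{c\xi/2}w'$ are square integrable, and let
$$\mathcal E_c[w]=\int_{\mathbb R}e^{c\xi}\Bigl(\tfrac12|w'|^2+V(w)\Bigr)d\xi .$$
The positive speeds for which $\mathcal E_c\ge0$ on $H^1_c$ form a half-line $[c_{\rm nl},+\infty)$, and $c_{\rm nl}\ge c_*$ (see [18] and [19, Section 2]). It is asked in [19] whether the equality $c_{\rm nl}=c_*$ forces the existence of a pulled front.

**Theorem 2.** *There is a smooth potential $V$ on $\mathbb R^2$, satisfying* (H$_{\rm coerc}$), *for which $0$ is an unstable critical point with $c_{\rm nl}=c_*=2$, and for which no rigid pulled front exists. All its rigid pushed fronts have speed exactly $2$.*

So the borderline case can be removed neither from the theorem of [19] nor from Theorem 1.

### 1.6 Principle of the proof and bibliographical comments

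The starting point of this work is the theorem of Oliver-Bonafoux and Risler [19]. It provides a rigid pulled or pushed front for $u_t=u_{xx}-\nabla V(u)$, and it also covers critical points that are not linearly unstable, which are not treated here. Like [17, 18], it relies on the energies $\mathcal E_c$, which are lost as soon as the diffusion coefficients differ. Other general constructions of rigid fronts use a comparison principle [1, 15, 24] or a KPP structure [13].

Modulated invasion fronts have been obtained near the onset of instability [7, 11] and in singular limits [6]. The closest global result that I know of is Scheel's construction, by the Conley index, of modulated fronts for the Cahn–Hilliard equation [21]. That equation is not of the form (1). The selection theorems of [2, 4] take the existence of a front as a hypothesis, and the reviews [3, 23] describe the general picture.

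The proof of Theorem 1 looks for fixed points of $\Phi_{c,T}$, as Weinberger does in the monotone case [24]. For $c>c_*$, the linear part of this map is a contraction in a weighted space. Two modifications turn the map into a self-map of a compact convex set, without creating spurious fixed points.

- The semi-flow is run for a longer time at places where the solution is large.
- The frame is sped up when the profile lies too far to the right. Treating the speed as an unknown in a topological argument goes back at least to [5].

The nonzero fixed points of the modified map are pushed fronts. The index of the zero fixed point cannot be read off the linearization, because profiles of large amplitude which have receded to the left are close to zero. It is computed as follows. If there is no rigid pushed front, then zero is the only fixed point for the time step $T/p$, where $p$ is a large prime, so its index is $1$. The mod $p$ theorem of Zabreiko–Krasnosel'skii and Steinlein [22, 25] then shows that its index for the time step $T$ is nonzero, whatever modulated pushed fronts there may be.

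A nonzero index gives a solution of a weakly forced problem. When the forcing resonates with a slowly decaying linear mode, the response is much larger than the forcing, and its translates converge to a front. It remains to let $c$ decrease to $c_*$.

Nothing is claimed about stability. In subcritical regimes the critical front is expected to be unstable. Outside the gradient case, the wake of the front is only shown to be bounded.

## 2 Preliminaries: weighted estimates and compactness of steep fronts

The three hypotheses of Theorem 1 are in force in Sections 2 and 3. Unless a norm is mentioned, convergence of functions is locally uniform.

### 2.1 Estimates on the semi-flow

Write $f(u)=Df(0)u+g(u)$, and let $G_t$ be the fundamental matrix of $u_t=A(\partial_x)u$. Then
$$S_tu=G_t*u+\int_0^tG_{t-t'}*g(S_{t'}u)\,dt',\qquad\int_{\mathbb R}e^{-\nu x}G_t(x)\,dx=e^{tA(\nu)}.\tag{4}$$
On bounded time intervals, the following classical estimates hold [12, Chapter 9]:
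$$|\partial_x^jG_t(x)|\le C_j\,t^{-(j+1)/2m}\exp\Bigl(-C_j^{-1}(x^{2m}/t)^{1/(2m-1)}\Bigr).\tag{5}$$
In particular, for every $a\geq 0$, the function $e^{a|x|}G_t$ is bounded in $L^1$ for bounded $t$, and is continuous in $L^1$ with respect to $t>0$.

For $a>0$, set
$$[u]_a(x)=\sup_y e^{-a|x-y|}|u(y)|.$$
Note that
$$[u]_a(x)\le\|u\|_\theta\,e^{-\theta x}\quad\text{if }0\le\theta\le a,\qquad\qquad\|\tau_yu\|_\theta=e^{-\theta y}\|u\|_\theta.\tag{6}$$

**Lemma 2.1** (locality, linearization and smoothing). *Fix $r,a>0$ and $0<t_0\le t_1$. There are a constant $C$ and a bounded nondecreasing function $\varepsilon$, with $\varepsilon(0^+)=0$, such that the following hold for $u,v\in\mathcal B_r$ and $0<t\le t_1$.*

1. $|S_tu-S_tv|\le C[u-v]_a$ *pointwise. In particular, $\|S_tu\|_\theta\le C\|u\|_\theta$ for $0\le\theta\le a$.*
2. $|S_tu-G_t*u|\le\varepsilon([u]_a)\,[u]_a$ *pointwise.*
3. *The functions $(x,t)\mapsto S_tu(x)$, for $u\in\mathcal B_r$, are uniformly equicontinuous on $\mathbb R\times[t_0,t_1]$.*

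*Proof.* For fixed $x$, convolution by $G_t$ is bounded for the norm $w\mapsto[w]_a(x)$, uniformly in $x$ and $t\leq t_1$. Since $g$ is Lipschitz on the ball of radius $b(r)$, (4) and Gronwall's lemma give $[S_tu-S_tv]_a\le C[u-v]_a$. This proves 1.

On the same ball, $|g(w)|\le\varepsilon_0(|w|)|w|$ for a bounded nondecreasing function $\varepsilon_0$ with $\varepsilon_0(0^+)=0$. Also $|S_{t'}u(x-z)|\le Ce^{a|z|}[u]_a(x)$. Hence 2 holds with
$$\varepsilon(\varrho)=C\int_0^{t_1}\!\!\int_{\mathbb R}e^{a|z|}|G_{t'}(z)|\,\varepsilon_0(Ce^{a|z|}\varrho)\,dz\,dt',$$
which tends to $0$ with $\varrho$ by dominated convergence.

For 3, the times $t'\in[t-\rho,t]$ contribute $O(\rho)$ to (4). The other terms are convolutions of uniformly bounded functions with the kernels $G_{t''}$, $\rho\le t''\le t_1$, which form a continuous, hence compact, family in $L^1$. ∎

By 1 and 3, if $u_n\to u$ in $\mathcal B_r$ and $t_n\to t>0$, then $S_{t_n}u_n\to S_tu$.

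**Lemma 2.2** (a priori bounds). *Every front belongs to $\mathcal B_R$. The speeds of the fronts with $\|\phi\|_{\eta_*}<\infty$ have an upper bound independent of the period.*

*Proof.* A rigid front has every period, so assume $T>0$. Since $S_t\phi=\tau_{cnT}S_{t+nT}\phi$ for all $n$, (H$_{\rm diss}$) gives $S_t\phi\in\mathcal B_R$ for all $t\ge0$. Iterating Lemma 2.1 over unit time intervals,
$$e^{\eta_*cnT}\|\phi\|_{\eta_*}=\|S_{nT}\phi\|_{\eta_*}\le C^{nT+1}\|\phi\|_{\eta_*},$$
with $C\ge1$ independent of $\phi$ and $T$. Hence $c\le(\ln C)/\eta_*$. ∎

### 2.2 Resonant decay rates

Put $\Omega_T=(2\pi/T)\mathbb Z$ for $T>0$, and $\Omega_0=\{0\}$. Define
$$\Sigma(c,T)=\{-\operatorname{Re}\nu:\ \Delta_c(i\omega,\nu)=0\text{ for some }\omega\in\Omega_T\}.$$
This set is locally finite. Indeed, by (2), a bound on $\operatorname{Re}\nu$ gives a bound on $\nu$, hence on $\omega$, and $\Delta_c(i\omega,\cdot)$ is a polynomial of degree $2md$.

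On the line $\operatorname{Re}\nu=-\eta_*$, the eigenvalues of $A(\nu)+c\nu$ have real part at most $(c_*-c)\eta_*$. Therefore
$$\eta_*\notin\Sigma(c,T)\quad\text{whenever }c>c_*.\tag{7}$$
Multiplication by $e^{\theta x}$ conjugates the operator $u\mapsto\tau_{ct}G_t*u$ to convolution by the Schwartz kernel $H_t(x)=e^{\theta x}G_t(x+ct)$. By (4), its Fourier transform is
$$\widehat H_t(k)=e^{t(A(\nu)+c\nu)},\qquad\nu=-\theta+ik.\tag{8}$$

**Lemma 2.3** (slow mode at the linear frequency). *Let $0<\theta<\eta_*$. For $c>c_*$ close enough to $c_*$, the polynomial $\Delta_c(i\omega_*,\cdot)$ has a root $\nu$ with $\theta<-\operatorname{Re}\nu<\eta_*$.*

*Proof.* Take a closed disc centred at $\nu_*$, of radius less than $\eta_*-\theta$, which contains no other root of $\Delta_{c_*}(i\omega_*,\cdot)$. For $(c,\lambda)$ in a small convex neighbourhood of $(c_*,i\omega_*)$, the polynomial $\Delta_c(\lambda,\cdot)$ has no root on its boundary.

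In the convex part of this neighbourhood where $\operatorname{Re}\lambda>(c_*-c)\eta_*$, there is no root on the line $\operatorname{Re}\nu=-\eta_*$ either. So the number of roots in the open right half-disc is constant on this part. By (3), this number is positive at $(c_*,\lambda_n)$ for large $n$. It is therefore positive at $(c,i\omega_*)$. ∎

### 2.3 Steepness and limits of fronts

In Lemmas 2.4 and 2.6 the following are given: numbers $\theta>0$ and $T\ge0$, functions $u_n\in\mathcal B_r$, speeds $c_n\to c$, and, for every $t\in\mathbb T_T$, times $t_n\to t$. The corresponding errors are
$$e_n^t=u_n-\Phi_{c_n,t_n}u_n .$$

**Lemma 2.4** (small peaks are resonant). *Suppose that $\varrho_n=|u_n(0)|$ is positive and tends to $0$, that*
$$|u_n(x)|\le2\varrho_n e^{-\theta x+|x|/n}\quad\text{for all }x,$$
*and that $e_n^t/\varrho_n\to0$ for every $t\in\mathbb T_T$. Then $\theta\in\Sigma(c,T)$.*

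*Proof.* Let $z_n=u_n/\varrho_n$ and $a=\theta+1$. Since $[u_n]_a(x)\le2\varrho_ne^{a|x|}$, conclusion 2 of Lemma 2.1 gives
$$z_n-\tau_{c_nt_n}G_{t_n}*z_n\to0 .$$
By (5), the convolutions are equicontinuous on compact sets. So a subsequence of $(z_n)$ converges to a function $z$ with $|z(0)|=1$ and $|z(x)|\le2e^{-\theta x}$. By dominated convergence, $z=\tau_{ct}G_t*z$ for all $t\in\mathbb T_T$.

The function $w=e^{\theta x}z$ is bounded and nonzero, and $(I-\widehat H_t)\widehat w=0$. At a point $k$ of the support of $\widehat w$, the matrix $I-\widehat H_t(k)$ is therefore singular for all $t\in\mathbb T_T$. By (8), $A(\nu)+c\nu$ has an eigenvalue in $i\Omega_T$. ∎

**Lemma 2.5** (possible steepnesses). *If a front of speed $c$ and period $T$ has a finite positive steepness $\theta$, then $\theta\in\Sigma(c,T)$.*

*Proof.* Let $w(x)=e^{\theta x}|\phi(x)|$ and $n\ge1$. The function $w(x)e^{-|x|/n}$ tends to $0$ at both ends, whereas $w(x)e^{x/n}$ is unbounded at $+\infty$. Choose $y_n\ge n$ such that
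$$w(y_n)e^{(y_n-n)/n}>\sup_{x\le n}w(x),$$
and let $x_n$ maximize $w(x)e^{-|x-y_n|/n}$. Then $x_n>n$, $w(x_n)>0$, and $w(x_n+x)\le w(x_n)e^{|x|/n}$ for all $x$. Lemma 2.4 applies to $u_n=\tau_{x_n}\phi$, with zero errors. ∎

In particular, a pulled front cannot be rigid when $\eta_*\notin\Sigma(c_*,0)$.

**Lemma 2.6** (compactness). *Suppose that $\theta\notin\Sigma(c,T)$, that $0<\|u_n\|_\theta<\infty$, and that $\|e^t_n\|_\theta=o(\|u_n\|_\theta)$ for every $t\in\mathbb T_T$. Then there is a front $\phi$ of speed $c$ and period $T$ with $\|\phi\|_\theta<\infty$.*

*Proof.* The hypotheses are unchanged when the $u_n$ are translated. By (6), one may thus assume that $\|u_n\|_\theta=1$. Choose $x_n$ with $e^{\theta x_n}|u_n(x_n)|\ge1/2$. These points are bounded below, because $|u_n|\le r$. They are also bounded above: if a subsequence tended to $+\infty$, Lemma 2.4 would apply to $\tau_{x_n}u_n$.

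By conclusion 3 of Lemma 2.1, and since $e^t_n\to0$, a subsequence of $(u_n)$ converges to some $\phi\in\mathcal B_r$. This limit is nonzero because $(x_n)$ is bounded. It satisfies $\|\phi\|_\theta\le1$, and $\Phi_{c,t}\phi=\phi$ for all $t\in\mathbb T_T$. ∎

The errors can be taken to vanish when the $u_n$ are fronts of speeds $c_n\to c$ and positive periods $T_n\to T$. Take $t_n=T_n$ if $T>0$, and $t_n=T_n\lceil t/T_n\rceil$ if $T=0$.

## 3 Proof of Theorem 1

Write $\eta=\eta_*$. The *odd case* means that $f$ is odd and $\mathcal C=-\mathcal C$. The main step is the following proposition, which is proved in Sections 3.1 to 3.4.

**Proposition 3.1** (fronts above the linear speed). *Let $c>c_*$, $T>0$ and $\omega\in\Omega_T$. Let $\nu$ be a root of $\Delta_c(i\omega,\cdot)$, and let $0<\theta<-\operatorname{Re}\nu<\eta$. Suppose either that no rigid pushed front has speed at least $c$, or that the odd case holds. Then there is a front $\phi$ of speed $c$ and period $T$ with $\|\phi\|_\theta<\infty$.*

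### 3.1 Local acceleration of the semi-flow

The sets $\mathcal B_r$ need not be invariant under the semi-flow. This is repaired as follows. Given a time step $h>0$, set
$$r=b(R+3)+1,\qquad t_1=\max(h,t(r)).$$
Let $\Theta:[0,\infty)\to[h,t_1]$ be a Lipschitz function equal to $h$ on $[0,R+1]$ and to $t_1$ on $[R+2,\infty)$. For $0<\gamma\le1$ and $u\in\mathcal B_r$, define
$$Qu(x)=\bigl(S_{\Theta([u]_\gamma(x))}u\bigr)(x).$$
The function $[u]_\gamma$ is $\gamma r$-Lipschitz and depends continuously on $u$. By Lemma 2.1, the map $Q$ is continuous and commutes with translations. Moreover, uniformly in $\gamma$ and $u$, the functions $Qu$ are equicontinuous and
$$\|Qu\|_\eta\le C\|u\|_\eta.\tag{9}$$

**Lemma 3.2** (invariance without spurious orbits). *Let $p\ge1$ be an integer and $Y>0$. If $\gamma$ is small enough, then:*

1. $Q\mathcal B_r\subset\mathcal B_r$;
2. *if $u\in\mathcal B_r$, $1\le j\le p$, $|y|\le Y$ and $\|u-\tau_yQ^ju\|_\infty\le\gamma$, then $Q^ju=S_{jh}u$.*

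*Proof.* The values of $Qu$ lie in $\mathcal C$. If $[u]_\gamma(x)\ge R+2$, then $|Qu(x)|\le R$ by the choice of $t_1$.

Otherwise, $|u|\le R+3$ within the distance $\ell=\gamma^{-1}\ln\frac{R+3}{R+2}$ of $x$. On this interval $u$ agrees with its truncation $u\min(1,(R+3)/|u|)$. The truncation belongs to $\mathcal B_{R+3}$, because $\mathcal C$ is convex and contains $0$. Conclusion 1 of Lemma 2.1, with $a=1$, gives
$$|Qu(x)|\le b(R+3)+Cre^{-\ell}\le r$$
for small $\gamma$. This proves 1.

For 2, it suffices to show that $\|Q^iu\|_\infty\le R+1$ for $0\le i<j$. Suppose that this fails for data $(u_n,y_n)$ along a sequence $\gamma_n\to0$, and write $u_n^k=Q^ku_n$. After extracting and translating, $i$ and $j$ are fixed, $y_n\to y$, and $|u^i_n(0)|>R+1$.

The functions $u_n^k$ with $1\le k\le j$ are equicontinuous, and $u_n^0=\tau_{y_n}u_n^j+o(1)$. Hence, along a subsequence, $u_n^k\to u^k$ for $0\le k\le j$. The Lipschitz constants of the functions $\Theta([u_n^k]_{\gamma_n})$ tend to $0$, so along a further subsequence these functions converge to *constants* $\vartheta_k\in[h,t_1]$. In the limit,
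$$u^{k+1}=S_{\vartheta_k}u^k\quad(0\le k<j),\qquad u^0=\tau_yu^j .$$
Thus $u^i=\tau_yS_\vartheta u^i$, with $\vartheta=\vartheta_0+\dots+\vartheta_{j-1}>0$. Iterating this identity and using (H$_{\rm diss}$) gives $\|u^i\|_\infty\le R$. This contradicts $|u^i(0)|\ge R+1$. ∎

### 3.2 A self-map of a compact convex set

Let $c,T,\omega,\nu,\theta$ be as in Proposition 3.1. Since fronts are bounded, $\theta$ may be increased slightly, so that $\theta\notin\Sigma(c,T)$.

**Time step.** In the odd case, put $p=1$. Otherwise, choose a prime $p$ such that
$$\text{no front of period }T/p\text{ and speed at least }c\text{ satisfies }\|\phi\|_\eta<\infty.\tag{10}$$
Such a prime exists. If not, there would be such fronts with periods tending to $0$. Their speeds are bounded by Lemma 2.2. By (7) and Lemma 2.6, there would be a rigid front of speed at least $c$ with $\|\phi\|_\eta<\infty$. By (7) and Lemma 2.5, it would be pushed, contrary to the assumption.

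In both cases, set $h=T/p$.

**Adapted norm.** Let $X$ be the Banach space of continuous functions with $\|u\|_\eta<\infty$, and let $Lu=\tau_{ch}G_h*u$. On $X$, this operator is conjugate to convolution by the kernel $H_h$ of (8), taken with the weight $\eta$. The eigenvalues of $\widehat H_h(k)$ have modulus at most $\kappa_0=e^{-h\eta(c-c_*)}<1$.

For $|\zeta|>\kappa_0$, the function $(\zeta-\widehat H_h)^{-1}-\zeta^{-1}$ is of Schwartz class, so that $\zeta-L$ is invertible. Hence the spectral radius of $L$ is at most $\kappa_0$. Fix $\kappa\in(\kappa_0,1)$ and set
$$\|u\|_*=\sup_{n\ge0}\kappa^{-n}\|L^nu\|_\eta .$$
This norm is equivalent to $\|\cdot\|_\eta$, and
$$\|Lu\|_*\le\kappa\|u\|_*,\qquad\|\tau_yu\|_*=e^{-\eta y}\|u\|_* .$$

**The map.** Let $M=1/(1-\kappa)$ and $K_0=\{u\in\mathcal B_r:\|u\|_*\le M\}$. This set is convex. It is closed under locally uniform convergence, because each $L^nu(x)$ is continuous in $u\in\mathcal B_r$. For $u\in K_0$, define
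$$N(u)=\tau_{ch}Qu-Lu,\qquad\sigma(u)=\frac1\eta\ln\max\bigl(1,\|N(u)\|_*\bigr),\qquad F(u)=\tau_{ch+\sigma(u)}Qu .$$
By (9), $\sigma$ is bounded by a number $\bar\sigma>0$ independent of $\gamma$. Now fix $\gamma$ as in Lemma 3.2, with $Y=|c|T+\bar\sigma$.

**Lemma 3.3** (continuity and invariance). *The map $N$ is continuous from $K_0$, with locally uniform convergence, to the normed space $X$. The map $F$ is a continuous self-map of $K_0$.*

*Proof.* The map $N$ is continuous for locally uniform convergence. So it suffices to check that $e^{\eta x}|N(u)(x)|\to0$ as $x\to\pm\infty$, uniformly on $K_0$.

At $-\infty$ this holds because $N(u)$ is uniformly bounded. Since $|u(x)|\le\min(r,Me^{-\eta x})$, the function $[u]_\gamma$ tends to $0$ at $+\infty$, uniformly on $K_0$. Hence $Qu=S_hu$ on a fixed right half-line, and conclusion 2 of Lemma 2.1 gives the claim at $+\infty$.

It follows that $\sigma$ and $F$ are continuous. Finally, $F(u)\in\mathcal B_r$ by Lemma 3.2, and
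$$\|F(u)\|_*=e^{-\eta\sigma(u)}\|Lu+N(u)\|_*\le\kappa M+1=M.\qquad∎$$

The functions in $F(K_0)$ share a modulus of continuity, which may be chosen to be valid for all $1$-Lipschitz functions as well. Let $K$ be the set of elements of $K_0$ with this modulus. It is a compact convex subset of the Banach space $Z$ of continuous functions with finite norm $\sup_x e^{-|x|}|u(x)|$. Moreover $F(K)\subset K$ and $F(0)=0$.

Since $N(0)=0$, there is a neighbourhood $U$ of $0$ in $K$ on which $\sigma\circ F^j=0$ for $0\le j<p$. Thus
$$F^pu=\tau_{cT}Q^pu\quad\text{for }u\in U.\tag{11}$$

### 3.3 Index of the origin

Let $\widetilde F:Z\to Z$ be continuous, with relatively compact range and $\widetilde F(0)=0$. If $0$ is an isolated fixed point, let $\operatorname{ind}(\widetilde F)$ be the Leray–Schauder degree of $I-\widetilde F$ on a small ball centred at $0$. Three classical facts will be used.

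- (a) If $0$ is the only fixed point, then $\operatorname{ind}(\widetilde F)=1$ [14].
- (b) If $p$ is prime and $0$ is an isolated fixed point of $\widetilde F^p$, then $\operatorname{ind}(\widetilde F^p)\equiv\operatorname{ind}(\widetilde F)\pmod p$ [22, 25].
- (c) If $\widetilde F$ is odd and $0$ is an isolated fixed point, then $\operatorname{ind}(\widetilde F)$ is odd (Borsuk's theorem [14]).

Let $\pi:Z\to K$ be a continuous retraction, and take $\widetilde F=F\circ\pi$, so that $\widetilde F^p=F^p\circ\pi$. In the odd case, $K$ is symmetric and $F$ is odd. Replacing $\pi(u)$ by $\frac12(\pi(u)-\pi(-u))$ then makes $\widetilde F$ odd.

Suppose that $F^p$ has a nonzero fixed point in $U$. By (11) and Lemma 3.2, it is a front of speed $c$ and period $T$. It belongs to $X$, so Proposition 3.1 holds. From now on, assume that there is no such fixed point. Then
$$\operatorname{ind}(\widetilde F^p)\ne0.\tag{12}$$
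In the odd case, this follows from (c). Otherwise, let $u$ be a fixed point of $F$. By Lemma 3.2 with $j=1$, it satisfies $u=\Phi_{c',h}u$, where $c'=c+\sigma(u)/h\ge c$. So $u=0$ by (10), and (12) follows from (a) and (b).

### 3.4 Response to a small resonant forcing

Let $q\in\mathbb C^d\setminus\{0\}$ satisfy $q^\top(A(\nu)+c\nu)=i\omega q^\top$. For bounded $u\in X$, set
$$\Lambda(u)=\int_{\mathbb R}e^{-\nu x}q^\top u(x)\,dx .$$
The integral converges because $0<-\operatorname{Re}\nu<\eta$. By (4),
$$\Lambda(L^pu)=e^{i\omega T}\Lambda(u)=\Lambda(u).\tag{13}$$
Since $\mathcal C$ has nonempty interior, it contains a vector $v$ with $q^\top v\ne0$. Multiplying $v$ by a small nonnegative bump function, supported close to the origin, gives a compactly supported $\psi\in K$ with $\Lambda(\psi)\ne0$.

By (12), for small $\delta>0$, the map $(1-\delta)\widetilde F^p+\delta\psi$ has a fixed point $u_\delta$ in $U$. By (11), $\|u_\delta-\tau_{cT}Q^pu_\delta\|_\infty\le2r\delta$. Lemma 3.2 therefore shows that, for small $\delta$,
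$$u_\delta=(1-\delta)\Phi_{c,T}u_\delta+\delta\psi.\tag{14}$$

**Lemma 3.4** (amplification). *As $\delta\to0$, $\|u_\delta\|_\theta/\delta\to+\infty$.*

*Proof.* Suppose instead that $\|u_\delta\|_\theta=O(\delta)$ along a sequence. Write (14) as
$$u_\delta=L^pu_\delta+\rho_\delta+\delta\psi.\tag{15}$$
By (6) and Lemma 2.1 with $a=\eta$,
$$|\rho_\delta(x)|\le\varepsilon_\delta(x)\min\bigl(\delta e^{-\theta x},\ \|u_\delta\|_\eta e^{-\eta x}\bigr),\tag{16}$$
where the functions $\varepsilon_\delta$ are uniformly bounded and tend to $0$ uniformly on every right half-line.

The operator $I-L^p$ is invertible on $X$. Using the first bound of (16) for $x\le0$ and the second for $x\ge0$,
$$\|u_\delta\|_\eta\le C(\|\rho_\delta\|_\eta+\delta)\le C'\delta+o(1)\|u_\delta\|_\eta .$$
Hence $\|u_\delta\|_\eta=O(\delta)$. Since $\theta<-\operatorname{Re}\nu<\eta$, (16) and dominated convergence now give $\Lambda(\rho_\delta)=o(\delta)$. But (13) and (15) give $\Lambda(\rho_\delta)=-\delta\Lambda(\psi)$, a contradiction. ∎

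By (14) and Lemma 3.4,
$$\|u_\delta-\Phi_{c,T}u_\delta\|_\theta\le C\delta\,(\|u_\delta\|_\theta+1)=o(\|u_\delta\|_\theta).$$
Lemma 2.6 provides a front of speed $c$ and period $T$ with $\|\phi\|_\theta<\infty$. Proposition 3.1 is proved. ∎

### 3.5 Obtaining the critical front

Suppose that conclusion 2 of Theorem 1 fails, or that the odd case holds. Choose $\theta\in(0,\eta_*)$ such that $[\theta,\eta_*)$ does not meet $\Sigma(c_*,T_*)$. Let $c_n$ decrease strictly to $c_*$. Put $T_n=T_*$ if $T_*>0$, and $T_n=1/n$ if $T_*=0$. In both cases $\omega_*\in\Omega_{T_n}$.

By Lemma 2.3 and Proposition 3.1, for large $n$ there is a front $\phi_n$ of speed $c_n$ and period $T_n$ with $\|\phi_n\|_\theta<\infty$. Lemmas 2.2 and 2.6 then give a front of speed $c_*$ and period $T_*$ whose steepness is at least $\theta$. By Lemma 2.5, this steepness does not lie in $[\theta,\eta_*)$. The front is therefore critical. ∎

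## 4 Proof of the corollaries

### 4.1 Dissipativity

The estimates of this subsection are standard, and are included to justify the examples. The argument for case 1 follows Risler [20].

**Lemma 4.1** (sufficient conditions for dissipativity). *Hypothesis* (H$_{\rm diss}$) *holds with $\mathcal C=\mathbb R^d$ in each of the following cases.*

1. *The system is $u_t=Du_{xx}-\nabla V(u)$, with $D$ symmetric positive definite and $V$ satisfying* (H$_{\rm coerc}$).
2. *The symmetric part of $(-1)^mP_{2m}$ is negative definite, $u\cdot f(u)/|u|^2\to-\infty$ as $|u|\to\infty$, and $|f(u)|\le C(1+|u|^k)$ with $1\le k<4m+1$.*

*Proof of 1.* After a short time depending only on $r$, the solutions issuing from $\mathcal B_r$ are bounded in $C^1$. Set
$$E_y(t)=\int e^{-\kappa|x-y|}\Bigl(\tfrac12u_x\cdot Du_x+V(u)-\min V+\tfrac12|u|^2\Bigr)dx .$$
For small $\kappa>0$, integration by parts and (H$_{\rm coerc}$) give
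$$E_y'\le C-C^{-1}\int e^{-\kappa|x-y|}(|u_x|^2+|u|^2)\,dx .$$
Let $e^{-\kappa\ell}=1/4$. If $E_y'>-1$, then $u$ is bounded in $H^1(y-\ell,y+\ell)$ by a fixed constant. Therefore
$$E_y\le C_1+\tfrac14(E_{y-\ell}+E_{y+\ell})\le C_1+\tfrac12\sup_zE_z .$$

Suppose that $\sup_zE_z\le\Gamma$ at some time, with $\Gamma\ge4C_1$. As long as this supremum stays below $5\Gamma/4$, each $E_y$ which exceeds $7\Gamma/8$ decreases at least at unit rate. So the supremum never exceeds $\Gamma$, and it is at most $7\Gamma/8$ after a time $\Gamma/8$. Since it controls $\|u\|_\infty$, iteration gives (H$_{\rm diss}$).

*Proof of 2.* Let $I_y=\int|u|^2\cosh^{-2}(x-y)\,dx$. Gårding's inequality and the condition on $u\cdot f(u)$ give $I_y'\le C-I_y$. So $\sup_yI_y$ stays bounded, and falls below $C+1$ after a time depending only on $r$.

Suppose that $\sup_yI_y\le B^2$ from time $t_0$ on, and that $\|u(t_0)\|_\infty\le Y$ with $Y\ge1$. Put $t_2=\epsilon Y^{1-k}$, for a small fixed $\epsilon$. By (4), $\|u\|_\infty\le CY$ on $[t_0,t_0+t_2]$, and the integral term is at most $Y/4$. By (5), the linear term at time $t_0+t_2$ is at most $CBt_2^{-1/4m}$. Since $k-1<4m$, this is at most $Y/4$ once $Y\ge Y_0(B)$. So the bound $Y$ is halved repeatedly until it reaches $Y_0(B)$, which gives (H$_{\rm diss}$). ∎

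### 4.2 Gradient systems

Let $P$ and $f$ be as in Corollary 1, and let the hypotheses of Theorem 1 hold. The function $\alpha$ is even. It is also subharmonic, being the decreasing limit of the functions $2^{-n}\ln\|e^{2^nA(\nu)}\|$. By (2) and the maximum principle in the strip $|\operatorname{Re}\nu|\le\eta$, one has $s(\eta)\ge s(0)>0$ for all $\eta>0$. Hence $c_*>0$.

Define the energy density
$$e(u)=V(u)-\frac12\sum_{j=1}^m(-1)^j\,\partial_x^ju\cdot P_{2j}\partial_x^ju .$$

**Lemma 4.2** (wake of a front). *Let $\phi$ be a front of speed $c>0$ and period $T>0$. Every limit point $\bar u$ of $\tau_y\phi$ as $y\to-\infty$ is a stationary solution of period $cT$, and $\int_0^{cT}e(\bar u)\,dx<0$. If $\phi$ is rigid, then $\bar u$ is a constant, which is a critical point where $V<0$.*

*Proof.* Let $u$ be the corresponding entire solution. Parabolic regularity, applied to $u$ and to its difference quotients in time, shows that $\partial_x^ju$ for $j\le2m$ and $\partial_x^ju_t$ for $j<2m$ are bounded and uniformly continuous. Integration by parts gives
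$$\partial_te=-|u_t|^2+\partial_xJ,$$
where $J$ is bilinear in $(\partial_x^ju_t)_{j<m}$ and $(\partial_x^ju)_{j<2m}$.

Write $\langle w\rangle(\xi)=\int_0^Tw(\xi+ct,t)\,dt$. By periodicity $\langle\partial_te+c\,\partial_xe\rangle=0$, so that
$$\frac d{d\xi}\langle J+ce\rangle=\langle|u_t|^2\rangle .$$
The function $\langle J+ce\rangle$ is bounded and tends to $0$ at $+\infty$. Hence $\mathcal D=\int\langle|u_t|^2\rangle\,d\xi$ is finite, and $\langle J+ce\rangle\to-\mathcal D$ at $-\infty$. Moreover $\mathcal D>0$: otherwise $\phi$ would be $cT$-periodic and tend to $0$, so it would vanish.

Since $\mathcal D$ is finite, every limit point $\bar u$ is stationary, hence $cT$-periodic. For $\bar u$ one has $J=0$, so $\int_0^{cT}e(\bar u)\,dx=-\mathcal D<0$. If $\phi$ is rigid, this holds for every $T>0$, so that $\bar u$ is constant. ∎

*Proof of Corollary 1.* In case 1, the hypotheses of Theorem 1 hold by Lemma 4.1. For $\nu=-\eta+ik$, the Hermitian part of $A(\nu)$ is $A(-\eta)-k^2D$. So the maximum defining $s(\eta)$ is attained only at $k=0$, where the eigenvalues are real. Hence $T_*=0$, and Theorem 1 and Lemma 4.2 give the conclusion.

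In case 2, Lemma 4.2 excludes rigid fronts of positive speed. Theorem 1 therefore gives a critical front, and $T_*$ cannot vanish. The limit points in the wake have negative energy. They are nonconstant because $V\ge0$. ∎

### 4.3 Pulled fronts

*Proof of Corollary 2.* For conclusion 1, it suffices to exclude pushed fronts. This follows from a weighted estimate of the kind used in [10]. Let $\phi$ be a pushed front of speed $c$, and put $u(t)=\Phi_{c,t}\phi$ and $v(t)=e^{\eta_*x}u(t)$. Then $v(t)\in L^2$, and
$$v_t=Bv+e^{\eta_*x}g(u),$$
where $B$ has the symbol $A(\nu)+c\nu$, with $\nu=-\eta_*+ik$. This symbol is normal and its eigenvalues have nonpositive real parts, so $B$ generates a contraction semigroup on $L^2$. Therefore, for $t>0$,
$$\|v(t)\|_{L^2}^2\le\|v(0)\|_{L^2}^2+2\int_0^t\!\!\int e^{2\eta_*x}\,u\cdot g(u)\,dx\,dt'<\|v(0)\|_{L^2}^2 .$$
This contradicts periodicity.

For conclusion 2, consider the equation satisfied by $e^{-i\beta t}u$. It is dissipative and odd. Its matrix $A(\nu)$ has the eigenvalues $(1\pm i\beta)\nu^2+1\mp i\beta$. Thus $s(\eta)=1+(1+\beta^2)\eta^2$, the maximum being attained at $k=\pm\beta\eta$. This gives
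$$c_*=2\sqrt{1+\beta^2},\qquad\eta_*=(1+\beta^2)^{-1/2},\qquad\omega_*=0 .$$
The only roots of $\Delta_{c_*}(0,\cdot)$ are $-\eta_*(1\mp i\beta)$, so $\Sigma(c_*,0)=\{\eta_*\}$. The odd case of Theorem 1 gives a rigid critical front. As a nonzero solution of a $C^1$ ordinary differential equation, it has finite steepness. By Lemma 2.5 it is pulled. ∎

## 5 Proof of Theorem 2

The notation of this section is independent of the preceding ones. The potential will be quadratic near the origin. Further away, it will be defined through a Hamilton–Jacobi equation, which prescribes all the trajectories that can reach the quadratic region.

### 5.1 A circle of linear trajectories

Let
$$V_0(u)=-\tfrac12u_1^2-\tfrac38u_2^2,\qquad W_0(u)=-\tfrac12u_1^2-\tfrac34u_2^2,$$
so that $V_0=\frac12|\nabla W_0|^2+2W_0$. A potential equal to $V_0$ near the origin has $c_*=2$ and $\eta_*=1$.

For $\varphi\in\mathbb R/2\pi\mathbb Z$, put $b=\sin\varphi$ and $q=\cos\varphi$. Consider the equations
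$$q\tilde a-(1-q)\tilde p=2,\qquad(1+q)\tilde a+\tfrac32q\tilde p-\tfrac12\epsilon b^2\tilde a^2=2.\tag{17}$$
For $\epsilon=0$ they are linear, with determinant $1+q^2/2$, and their solution is
$$\tilde a=\frac{2+q}{1+q^2/2},\qquad\tilde p=\frac{-2}{1+q^2/2}.$$
By the implicit function theorem, for small $\epsilon>0$ they have a smooth solution with $\tilde a>0$ and $\tilde p<0$. Put $a=\epsilon(1-q)b\,\tilde a$ and $p=\epsilon(1-q)^2\tilde p$, and define
$$\Psi(\xi,\varphi)=\Bigl((a\xi+b)e^{-\xi},\ pe^{-\xi/2}+qe^{-3\xi/2}\Bigr).$$
For each $\varphi$, this is a solution of $\Psi_{\xi\xi}+2\Psi_\xi=\nabla V_0(\Psi)$. These solutions have two properties.

**(A)** Their decay rate at $+\infty$ is $1/2$ if $\varphi\ne0$, because then $p<0$. It is $3/2$ if $\varphi=0$, because then $a=b=p=0$.

**(B)** They do not vanish for $\xi\ge0$. Indeed, the first component is $b\,(1+\epsilon(1-q)\tilde a\,\xi)e^{-\xi}$, which vanishes only if $b=0$. In that case either $q=1$ and $p=0$, or $q=-1$ and $p<0$. Either way the second component is nonzero.

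Let dots denote derivatives with respect to $\varphi$, and put $S=\epsilon(1-q)^2$. Equations (17) give
$$a\dot b+p\dot q=\dot S,\qquad ab+\tfrac32pq-\tfrac12a^2=2S .$$
Consequently
$$\begin{aligned}e^{2\xi}\bigl(\Psi_\xi\cdot\Psi_{\xi\varphi}-\Psi_{\xi\xi}\cdot\Psi_\varphi\bigr)&=(a-b)\dot a+a\dot b+\tfrac12p\dot q-\tfrac32q\dot p\\&=2(a\dot b+p\dot q)-\frac d{d\varphi}\Bigl(ab+\tfrac32pq-\tfrac12a^2\Bigr)=0.\end{aligned}\tag{18}$$

For $\epsilon=0$, the map $\Psi$ is a diffeomorphism from $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ onto $\mathbb R^2\setminus\{0\}$. So, for small $\epsilon$, its restriction to $|\xi|\le1$ is an embedding whose image contains a neighbourhood of the annulus $\mathcal A=\{\frac12\le|u|\le2\}$. Define $W_\epsilon$ on this image by
$$W_\epsilon(\Psi)=\tfrac12V_0(\Psi)-\tfrac14|\Psi_\xi|^2 .$$
By the differential equation, the $\xi$-derivative of the right-hand side is $|\Psi_\xi|^2$. By (18), its $\varphi$-derivative is $\Psi_\xi\cdot\Psi_\varphi$. Therefore
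$$\nabla W_\epsilon(\Psi)=\Psi_\xi,\qquad\tfrac12|\nabla W_\epsilon|^2+2W_\epsilon=V_0.\tag{19}$$
Moreover $W_\epsilon\to W_0$ in $C^2(\mathcal A)$ as $\epsilon\to0$.

### 5.2 The potential and its fronts

Let $\chi$ be a smooth function equal to $1$ for $|u|\le3/2$ and to $0$ for $|u|\ge2$. Let $H$ be a smooth convex function with $H=0$ on $(-\infty,4]$ and $H'=1$ on $[5,\infty)$. For $|u|\ge1/2$, put
$$W=W_0+\chi\,(W_\epsilon-W_0)+H(|u|^2).$$
Fix $\epsilon>0$ so small that:

- $D^2W\ge-\frac74I$;
- $|\Psi|<3/2$ for all $\xi\ge0$;
- the closed curve $\Psi(0,\cdot)$ lies strictly between the circles of radii $1/2$ and $3/2$, and separates them.

Define
$$V=V_0\quad\text{for }|u|\le\tfrac32,\qquad\qquad V=\tfrac12|\nabla W|^2+2W\quad\text{for }|u|\ge\tfrac12 .$$
The two definitions agree by (19), so $V$ is smooth. For large $|u|$, it equals $\frac32u_1^2+\frac58u_2^2$ plus a constant. Hence (H$_{\rm coerc}$) holds, and all solutions of
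$$\phi''+2\phi'=\nabla V(\phi)\tag{20}$$
are global.

**Lemma 5.1** (trajectories reaching the inner disc). *Let $\phi$ be a nonzero solution of (20) which is bounded near $-\infty$ and takes a value of modulus at most $1/2$. After a translation, $|\phi|>1/2$ on $(-\infty,0]$, and $\phi=\Psi(\cdot,\varphi)$ on $[0,\infty)$ for some $\varphi$.*

*Proof.* By (20), $\phi'$ is also bounded near $-\infty$. The function $\frac12|\phi'|^2-V(\phi)$ has derivative $-2|\phi'|^2$. So the limit set of $(\phi,\phi')$ at $-\infty$ consists of equilibria. The origin is a sink for (20), so it is not one of them. As $V$ has no other critical point in the disc $|u|\le3/2$, it follows that $|\phi|>3/2$ near $-\infty$.

Thus $\phi$ meets the curve $\Psi(0,\cdot)$ for a first time, say at $\xi=0$ and at the point $\Psi(0,\varphi)$. Until then, $|\phi|>1/2$. On $(-\infty,0]$, the bounded function $z=\phi'-\nabla W(\phi)$ satisfies
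$$z'=-\bigl(2I+D^2W(\phi)\bigr)z,\qquad\text{hence}\qquad(|z|^2)'\le-\tfrac12|z|^2 .$$
Boundedness at $-\infty$ forces $z=0$. By (19), $\phi'(0)=\Psi_\xi(0,\varphi)$. For $\xi\geq0$, the function $\Psi(\cdot,\varphi)$ stays in the region where $V=V_0$, so it solves (20). Uniqueness gives the conclusion. ∎

By Lemma 5.1 and (A), a rigid front of speed $2$ has steepness $1/2$ or $3/2$. None of these fronts is pulled.

### 5.3 Nonlinear invasion speed

Consider the problem of minimizing
$$\int_{-\infty}^0e^{2\xi}\Bigl(\tfrac12|w'|^2+V(w)\Bigr)d\xi$$
among functions $w\in H^1_{\rm loc}((-\infty,0])$ with $w(0)=0$. The potential is bounded below, and radial projection onto a large disc does not increase the integral. So the direct method gives a bounded minimizer.

This minimizer extends to a solution of (20) which is bounded near $-\infty$ and vanishes at $\xi=0$. By Lemma 5.1 and (B), no nonzero solution has these properties. The minimum is therefore $0$.

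Translations multiply $\mathcal E_2$ by positive constants, so $\mathcal E_2[w]\ge0$ for every compactly supported $w\in H^1_2$. Since $|\nabla V(u)|\le C|u|$, the functional $\mathcal E_2$ is continuous on $H^1_2$. By density it is nonnegative there. Hence $c_{\rm nl}\le2$, and so $c_{\rm nl}=c_*=2$.

Finally, let $\phi$ be a rigid pushed front of speed $c\ge2$. It belongs to $H^1_2$. Multiplying the identity $(\frac12|\phi'|^2-V(\phi))'=-c|\phi'|^2$ by $e^{2\xi}$ and integrating by parts gives
$$\mathcal E_2[\phi]=\Bigl(1-\frac c2\Bigr)\int_{\mathbb R}e^{2\xi}|\phi'|^2\,d\xi .$$
The left-hand side is nonnegative, so $c=2$. Theorem 2 is proved. ∎
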